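\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Lpos}{\Lambda^{\mathrm{pos}}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Sb}{\overline{S}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
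\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Kleinian singularities, Nahm sums, duality]{Bundles on Kleinian singularities, Nahm sums,\\ and level--rank duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simply-connected simple algebraic group $G$ over $\C$ and every finite subgroup $\Gamma\subset SL_2(\C)$, we find the total dimension of the intersection cohomology of the Uhlenbeck spaces of principal $G$-bundles on $\C^2/\Gamma$, with any framing that reduces to a maximal torus. The generating function is an Euler product times a Nahm sum built from the Dynkin diagrams of $G$ and $\Gamma$. We list the Mirkovi\'c--Vilonen cycles of these spaces, and obtain a level--rank duality for an arbitrary pair of ADE diagrams.
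\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $G$ be a simply-connected simple algebraic group over $\C$, with maximal torus $T$, and let $\Gamma$ be a reductive subgroup of $SL_2(\C)$. Consider the $\Gamma$-equivariant $G$-bundles on $\PP^2$ that are framed along the line at infinity. When $\Gamma=\C^\times$, their moduli spaces are slices in the affine Grassmannian \cite{bf}, and geometric Satake describes their intersection cohomology. When $\Gamma=SL_2$, one obtains nilpotent orbits \cite{kr}, and the Springer correspondence plays the same role. Achar and Henderson \cite{ah} matched the two theories on small representations. Henderson \cite{he} then showed that the involution in their construction comes from the Weyl group of this $SL_2$.

This paper treats finite $\Gamma$, where an answer has been available only if one of the two groups has type $A$. For $G=SL_r$ the spaces are quiver varieties, governed by the affine Lie algebra attached to $\Gamma$ \cite{na}. For cyclic $\Gamma$, Braverman and Finkelberg \cite{bf} conjectured that they are governed by the dual affine Lie algebra of $G$. Where both descriptions apply, they are related by Frenkel's level--rank duality \cite{fr}. To our knowledge no formula was known for a pair such as $G=E_8$ and $\Gamma$ binary icosahedral, where neither description applies. We give one formula for all pairs, for the bundles that descend to the singular surface $S=\C^2/\Gamma$.

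From now on $\Gamma$ is finite and nontrivial. Fix $\mu:\Gamma\to T$ and $n\in\Q$. Let $\Bun^n_\mu$ be the smooth variety of framed $\Gamma$-equivariant $G$-bundles on $\PP^2$ with instanton number $n|\Gamma|$, such that $\Gamma$ acts by $\mu$ on the framing and trivially on the fibre at the origin. Let $\cU^n_\mu$ be its closure in the Uhlenbeck space of \cite{bfg}. This is an affine cone, so $\IH^*(\cU^n_\mu)$ is also the stalk of the intersection complex at the vertex.

Let $\alpha_i^\vee$, $i\in I$, be the simple coroots. Normalize the invariant form so that short coroots have square length $2$, and put $d_i=(\alpha_i^\vee,\alpha_i^\vee)/2$. Let $C=(C_{jk})_{j,k\in J}$ be the Cartan matrix of the ADE diagram of $\Gamma$. For $m\in\Z^{I\times J}$, set
\[
Q(m)=\frac12\sum_{i,i'\in I}\ \sum_{j,k\in J}(\alpha_i^\vee,\alpha_{i'}^\vee)\,(C^{-1})_{jk}\,m_{ij}m_{i'k}.
\]
The McKay correspondence identifies $(\Z^J/C\Z^J)^I$ with $\Hom(\Gamma,T)$, and we write $[m]$ for the class of $m$. Put $(x)_a=(1-x)(1-x^2)\cdots(1-x^a)$.

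\begin{thm}\label{thm:nahm}
For all $G$, $\Gamma$ and $\mu$ as above, $\IH^*(\cU^n_\mu)$ vanishes in odd degrees, and
\begin{equation}\label{eqn:nahm}
\sum_n \dim \IH^*(\cU^n_\mu)\,q^n
=\frac{1}{\prod_{i\in I}(q^{d_i})_\infty}
\sum_{\substack{m\in\N^{I\times J}\\ [m]=\mu}}
\frac{q^{Q(m)}}{\prod_{i,j}(q^{d_i})_{m_{ij}}}.
\end{equation}
\end{thm}

Suppose that $G$ is simply-laced, with Cartan matrix $C_G$. If the condition $[m]=\mu$ is dropped, the sum in \eqref{eqn:nahm} is the Nahm sum with matrix $C_G\otimes C^{-1}$. These series arose in the thermodynamic Bethe ansatz, and are a principal source of examples for Nahm's problem on modularity \cite{nahm,za}; see \cite{ww} for recent work. Theorem~\ref{thm:nahm} gives their coefficients a geometric meaning for every pair of ADE diagrams.

Each term of the sum comes from an explicit subvariety. Let $\C^\times$ act on $\cU^n_\mu$ by changing the framing through a regular cocharacter of $T$. Consider the points of $\Bun^n_\mu$ that flow to the vertex. By analogy with \cite{mv}, an irreducible component of this set is called an \emph{MV cycle} if its dimension is $\frac12\dim\Bun^n_\mu$.

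\begin{thm}\label{thm:mv}
The set of points of $\Bun^n_\mu$ that flow to the vertex has dimension at most $\frac12\dim\Bun^n_\mu$. The MV cycles are in natural bijection with the pairs $(m,\pi)$, where $m\in\N^{I\times J}$ satisfies $[m]=\mu$, each $\pi_{ij}$ is a partition with at most $m_{ij}$ parts, and
\[
n=Q(m)+\sum_{i,j}d_i|\pi_{ij}|.
\]
\end{thm}

Now let $G$ be simply-laced, so that the two diagrams can be exchanged. Let $H$ be the adjoint group of the type of $\Gamma$, with Coxeter number $h_H$. Let $X_G$ be the minimal resolution of the Kleinian singularity of the type of $G$. Let $\cC^n_H$ be the space of framed $H$-bundles of charge $n$ on $X_G$ that are trivial away from the exceptional curves. This is a fibre of the contraction from bundles on $X_G$ to bundles on the singular surface, and so is an analogue of a Springer fibre. Along each exceptional curve, such a bundle determines a connected component of the affine Grassmannian of $H$. It therefore has a \emph{class} in $\pi_1(H)^I=\Hom(\Gamma,T)$.

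\begin{thm}\label{thm:dual}
The space $\cC^n_H$ has dimension at most $h_Hn$. Transposition of partitions gives a bijection
\[
\{\text{MV cycles in $\Bun^n_\mu$}\}
\overset{\sim}{\longleftrightarrow}
\{\text{components of $\cC^n_H$ of dimension $h_Hn$ and class $\mu$}\}.
\]
\end{thm}

This resembles the identification of zero weight spaces of small representations with Springer representations \cite{re,ah}. A duality exchanging two ADE singularities is suggested by M-theory \cite{pz}.

The first half of the proof is hyperbolic restriction. Here we follow the work of Braverman, Finkelberg and Nakajima on $\C^2$ \cite{bfn,na2}; MV cycles for $G=SL_r$ and cyclic $\Gamma$ were studied in \cite{na}. The second half is the new ingredient. A bundle in the attracting set has a rational reduction to a Borel subgroup. We resolve the base points of this reduction by blowing up, and stratify by the resulting weighted cluster of infinitely near points. The strata of largest dimension come from disjoint chains of points, and the lengths of the chains form the partitions $\pi_{ij}$. No case analysis is needed. The method does not determine the individual Betti numbers, and other limitations are listed in Section~\ref{subsect:open}.

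Section~\ref{sect:not} sets up the moduli spaces. Section~\ref{sect:reduce} states two propositions and derives the three theorems from them. The propositions are proved in Sections~\ref{sect:hyp} and~\ref{sect:clusters}. Section~\ref{sect:conseq} gives examples and compares the results with earlier work.

\section{Notation and preliminaries}
\label{sect:not}

Until we come to Uhlenbeck spaces, $G$ may be any simple group. Fix a Borel subgroup $B=TN$, whose roots are the positive ones. Let $\Lambda=\Hom(\C^\times,T)$, let $\Lpos$ be the $\N$-span of the simple coroots, and let $\hgt$ be the height function on $\Lpos$. The dual Coxeter number is $h^\vee$.

Let $X\to S$ be the minimal resolution, with exceptional locus $E=\bigcup_{j\in J}E_j$, so that $E_j\cdot E_k=-C_{jk}$. Gluing $S$ and $X$ to the orbifold $X^\circ=[(\PP^2\smallsetminus0)/\Gamma]$ gives proper stacks $\Sb$ and $\Xb$. Their divisor at infinity is $\ell=[\ell_\infty/\Gamma]$. Thus $\Xb$ is smooth and $X^\circ=\Xb\smallsetminus E$.

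A \emph{modification} $\sigma:X'\to\Xb$ is a composition of blow-ups of points away from $\ell$. Its \emph{cluster} $\cK$ is the set of centres, including infinitely near ones. For $p\in\cK$, let $e_p$ and $D_p$ be the total and strict transforms in $X'$ of the exceptional curve of $p$. Then $e_p\cdot e_{p'}=-\delta_{pp'}$. The canonical bundle of $X'$ is $\cO(R-3\ell)$, where $R=\sum_pe_p$.

Line bundles on $\Xb$ of degree $0$ on $\ell$ are classified by their degrees on the $E_j$. The restriction of such a bundle to $\ell$ is given by a character of $\Gamma$, and this induces the isomorphism $\Z^J/C\Z^J\cong\Hom(\Gamma,\C^\times)$. For a $T$-bundle $\cT$ and a character $\eta$ of $T$, let $\cT_\eta$ be the associated line bundle. If $D$ is a complete curve, define $\delta_D(\cT)\in\Lambda$ by
\[
\deg(\cT_\eta|_D)=-\la\eta,\delta_D(\cT)\ra .
\]
For $m=(m_j)\in\Lambda^J$, let $\cT(m)$ be the $T$-bundle on $\Xb$ of degree $0$ on $\ell$ with $\delta_{E_j}=m_j$. Let $[m]\in\Hom(\Gamma,T)$ be its restriction to $\ell$. We write $m_j=\sum_im_{ij}\alpha_i^\vee$, so that $Q(m)=\frac12\sum_{j,k}(C^{-1})_{jk}(m_j,m_k)$.

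\begin{lem}\label{lem:coh}
Let $L=\sigma^*L_0(\sum_pa_pe_p)$ be a line bundle on $X'$ of degree $0$ on $\ell$. Then $H^0(L(-\ell))=H^2(L(-\ell))=0$, and
\[
h^1(L(-\ell))-h^1(L^{-1}(-\ell))=-\sum_pa_p.
\]
\end{lem}
\begin{proof}
By Serre duality, $H^2(L(-\ell))$ is dual to $H^0(L^{-1}(R-2\ell))$. On the complement of a finite set in $\PP^2$, the bundles $L(-\ell)$ and $L^{-1}(R-2\ell)$ become $\cO(-1)$ and $\cO(-2)$. This proves the vanishing. On $\Xb$ we have
\[
\chi(L_0(-\ell))=\chi(L_0^{-1}(-2\ell))=\chi(L_0^{-1}(-\ell)),
\]
by duality and because $\cO(-1)$ has no cohomology on $\ell_\infty$. Adding $\sum_pa_pe_p$ changes the Euler characteristic by $-\sum_pa_p(a_p-1)/2$. The formula follows.
\end{proof}

The next lemma is standard for rational singularities.

\begin{lem}\label{lem:descent}
Let $f$ be the map from $X'$ to $\Xb$ or to $\Sb$. Pull-back identifies $G$-bundles on the target with $G$-bundles on $X'$ that are trivial on every curve contracted by $f$. The same holds in families.
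\end{lem}
\begin{proof}
Let $V$ be a vector bundle that is trivial on every contracted curve. Let $Z>0$ be a divisor supported on a fibre of $f$, and let $K$ be the canonical divisor. By rationality, $-\frac12Z\cdot(Z+K)=\chi(\cO_Z)\geq1$. Hence some component $D$ of $Z$ has $(Z-D)\cdot D\leq1$, and so $H^1(D,V(D-Z))=0$. By induction, $H^1(Z,V)=0$, and a frame of $V$ on some component lifts to sections on $Z$. When the support of $Z$ is connected, these sections form a frame everywhere, because sections on each component are constant.

The theorem on formal functions now shows that $f_*V$ is locally free, that $f^*f_*V=V$, and that $R^1f_*V=0$. The last equality gives compatibility with base change. A reduction of $V$ to $G$ is a section of an affine fibre bundle, so it descends as well.
\end{proof}

A \emph{framed} bundle on $\Xb$ is a $G$-bundle $F$ together with an isomorphism between $F|_\ell$ and the bundle defined by $\mu$. Its \emph{charge} is $n=\frac1{2h^\vee}\int c_2(\ad F)$. Since triviality on $\PP^1$ is an open condition, $F$ is trivial on a general line of $\PP^2$. In particular it has no nontrivial framed automorphisms. Let $\cB^n_\mu$ be the algebraic space of framed bundles of charge $n$. By Riemann--Roch, the number
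\[
e(n,\mu)=-\tfrac12\chi(\ad F(-\ell))
\]
depends only on $n$ and $\mu$. It equals $h^\vee n$ when $\mu$ is trivial.

An equivariant bundle on $\PP^2$ descends to $\Sb$ exactly when $\Gamma$ acts trivially on its fibre at the origin. So for simply-connected $G$, Lemma~\ref{lem:descent} gives
\begin{equation}\label{eqn:open}
\Bun^n_\mu=\{F\in\cB^n_\mu\mid F\text{ is trivial on every }E_j\}.
\end{equation}
This variety has tangent spaces $H^1(\ad F(-\ell))$ and dimension $2e(n,\mu)$.

\begin{defn}
A \emph{flag} of a framed bundle $F$, on $\Xb$ or on $\PP^2$, is a rational section of $F/B$ that is regular along the divisor at infinity and restricts there to the standard reduction. Its \emph{base points} are the finitely many points where it is not regular.
\end{defn}

A flag is unique if it exists. Indeed, it has degree $0$ on a general line, where $F$ is trivial, so it is constant on that line and determined by its value at infinity. In particular, a flag of an equivariant bundle on $\PP^2$ is $\Gamma$-invariant. It is therefore the same thing as a flag of the corresponding bundle on $\Xb$.

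For $\mu$ trivial, let $\cC^n\subset\cB^n_1$ consist of the bundles whose framing extends to a trivialization on $X^\circ$. This subset is closed. To see this, let $V$ be the rank $r$ bundle associated to a faithful representation. The framing extends to the $a$-th infinitesimal neighbourhood of $\ell$ if and only if $h^0(V|_{a\ell})\geq r$, which is a closed condition. If this holds for all $a$, then the Enriques--Severi--Zariski lemma gives $r$ sections of the reflexive extension of $V$ to $\PP^2$. They form a frame along $\ell_\infty$, and hence everywhere.

For the rest of this section, $G$ is simply-connected. Let $\Bun(d)$ be the variety of framed $G$-bundles on $\PP^2$ of instanton number $d$. Fix an embedding $G\subset SL_r$. It embeds $\Bun(d)$ in a Gieseker space $\fM$ of framed torsion-free sheaves, which is smooth and symplectic. The symplectic form restricts to a symplectic form $\Omega$ on $\Bun(d)$, given by Serre duality on $H^1(\ad F(-1))$. There is a projective map from $\fM$ to the affine cone $\fM_0$ of pairs consisting of a framed vector bundle and an effective $0$-cycle on $\C^2$. Up to a finite bijective morphism, the Uhlenbeck space is the closure of $\Bun(d)$ in $\fM_0$ \cite[\S\S5--6]{bfg}. Let $\cU(d)$ be its normalization.

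\begin{lem}\label{lem:uhl}
The map $\cU(d)\to\fM_0$ is finite and injective. The variety $\cU(d)$ has smooth locus $\Bun(d)$, and it has symplectic singularities in the sense of \cite{be}.
\end{lem}
\begin{proof}
In the formula for the stalks of the intersection complex in \cite[\S7]{bfg}, the lowest nonzero cohomology is always one-dimensional. So the Uhlenbeck space is unibranch, which gives injectivity. The boundary is the closure of the stratum $\Bun(d-1)\times\C^2$ \cite[\S7]{bfg}. At a general point of that stratum, factorization \cite[\S6]{bfg} identifies $\cU(d)$ \'etale locally with the product of a smooth variety and the closure of the minimal nilpotent orbit. So every boundary point is singular. Finally, $\Omega$ extends to any resolution of $\cU(d)$ that maps to $\fM$.
\end{proof}

We may therefore regard $\cU^n_\mu$ as a subvariety of $\cU(n|\Gamma|)$. Let $\C^\times$ act by changing the framing through a regular cocharacter of $T$, chosen so that limits at $t\to0$ correspond to the Borel subgroup $B$. The following description is familiar; compare \cite{bfn}.

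\begin{lem}\label{lem:limit}
A bundle $F\in\Bun(d)$ has a limit as $t\to0$ if and only if it has a flag. The limit in $\fM_0$ is then the trivial bundle together with a $0$-cycle whose support is the set of base points.
\end{lem}
\begin{proof}
Let $V$ be the associated vector bundle. By properness, the limit exists in $\cU(d)$ if and only if it exists in $\fM$. By the Rees construction, this happens if and only if the weight filtration of $V|_{\ell_\infty}$ extends to a filtration of $V$ by saturated subsheaves. The limit is then $\gr V$.

Such a filtration is a rational section of a bundle of partial flag varieties, which contains $F/B$ as a closed subbundle. The section has degree $0$ on a general line, so it is constant there. It therefore lies in $F/B$ and is a flag. Conversely, a flag gives such a filtration.

The sheaf $\gr V$ is locally free exactly where the flag is regular. Its double dual is a sum of line bundles of degree $0$, and so is trivial.
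\end{proof}

\section{Reduction to base point calculations}
\label{sect:reduce}

The theorems will be deduced from two propositions. The first describes the bundles that have a flag.

\begin{prop}\label{prop:general}
Let $G$ be any simple group. The bundles in $\cB^n_\mu$ that have a flag form a finite disjoint union of irreducible constructible sets $M_\tau$. Each $M_\tau$ is the image of a quasi-finite morphism from a smooth irreducible variety $\tM_\tau$. There is a smooth morphism $b:\tM_\tau\to(X\smallsetminus E)^{k(\tau)}$, whose nonempty fibres are irreducible, that lists without repetition the base points lying in $X\smallsetminus E$. Moreover:
\begin{enumerate}
\item\label{it:dim} We have $\dim M_\tau\leq e(n,\mu)+k(\tau)$. Call $\tau$ \emph{extremal} if equality holds. The extremal $\tau$ are in bijection with the triples $(m,\pi,\nu)$, where $m\in\Lambda^J$ satisfies $[m]=\mu$, and $\pi_{ij}$, $\nu_i$ are partitions such that
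\[
n=Q(m)+\sum_{i,j}d_i|\pi_{ij}|+\sum_id_i|\nu_i|.
\]
\item\label{it:perm} If $\tau$ is extremal, the base points in $X\smallsetminus E$ are labelled by the parts of the $\nu_i$. The lists attached to a given bundle form one orbit under the permutations of equal parts within each $\nu_i$.
\item\label{it:triv} If $\tau$ is extremal, then $M_\tau$ contains a bundle that is trivial on $E_j$ if and only if $m_j\in\Lpos$ and each $\pi_{ij}$ has at most $m_{ij}$ parts.
\item\label{it:central} Let $\mu$ be trivial and let $\tau$ be extremal with $k(\tau)=0$. Write $m_j=-\sum_kC_{jk}\lambda_k$ with $\lambda_k\in\Lambda$. Then $M_\tau\subset\cC^n$ if and only if every $\lambda_j$ is dominant and every part of $\pi_{ij}$ is at most $\la\alpha_i,\lambda_j\ra$.
\end{enumerate}
\end{prop}

For the second proposition, $G$ is simply-connected. The group $\Gamma$ acts on $\cU(d)$ through its action on $\PP^2$ and, by $\mu$, on the framing. This action preserves $\Omega$ and commutes with $\C^\times$. Let $M$ be a connected component of $\Bun(d)^\Gamma$, and let $U$ be its closure. Let $A\subset U$ be the set of points that have a limit as $t\to0$, and let $p:A\to U^{\C^\times}$ be the limit map. An irreducible closed subvariety $Y$ of $A\cap M$ is \emph{relevant} if
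\[
2\dim Y-\dim p(Y)=\dim M.
\]
In that case, let $L_Y$ be the permutation local system, defined on a dense open subset of $p(Y)$, given by the irreducible components of the general fibres of $Y\to p(Y)$.

\begin{prop}\label{prop:hyp}
The graded vector spaces
\[
\IH^*(U)\qquad\text{and}\qquad\bigoplus_{Y\text{ relevant}}\IH^*\bigl(\overline{p(Y)},L_Y\bigr)
\]
have the same total dimension in even degrees, and the same total dimension in odd degrees.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:mv}]
By Lemma~\ref{lem:limit}, a bundle flows to the vertex if and only if it has a flag with no base points outside the origin. So the set in question is the union of the sets $M_\tau\cap\Bun^n_\mu$ with $k(\tau)=0$. Its dimension is at most $e(n,\mu)$, and its components of that dimension come from the extremal $\tau$ for which the intersection is nonempty. Triviality on $E_j$ is an open condition and $M_\tau$ is irreducible. So by \eqref{eqn:open}, the intersection is nonempty exactly when the condition in Proposition~\ref{prop:general}\eqref{it:triv} holds for all $j$.
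\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nahm}]
The action of $\Gamma$ on the fibre at the origin is locally constant up to conjugacy. So $\Bun^n_\mu$ is a union of connected components of $\Bun(n|\Gamma|)^\Gamma$, and we may apply Proposition~\ref{prop:hyp} to each of them.

Suppose that $M_\tau$ meets $\Bun^n_\mu$, and put $k=k(\tau)$. Let $\tM_\tau^\circ\subset\tM_\tau$ be the preimage of $\Bun^n_\mu$, a dense open subset. By Lemma~\ref{lem:limit}, a point of $\tM_\tau^\circ$ with base points $\Gamma x_1,\dots,\Gamma x_k$ has limit cycle
\[
c_0[0]+\sum_{a=1}^kc_a\sum_{\gamma\in\Gamma}[\gamma x_a],\qquad c_1,\dots,c_k>0.
\]
The $c_a$ are constant, by continuity. So on $\tM_\tau^\circ$, the limit map is the composition of $b$ with a finite map defined on $S^k$. Its image has dimension $2k$, and its fibres have dimension $\dim M_\tau-2k$. If the general point of an irreducible variety $Y$ lies in $M_\tau$, it follows that
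\[
2\dim Y-\dim p(Y)\leq2(\dim M_\tau-2k)+2k\leq2e(n,\mu).
\]
Equality holds if and only if $\tau$ is extremal and $Y$ is the closure of $M_\tau\cap\Bun^n_\mu$.

In that case, let $k_{ia}$ be the number of parts of $\nu_i$ equal to $a$, and put $\Sigma=\prod_{i,a}\Sym^{k_{ia}}S$. By Proposition~\ref{prop:general}\eqref{it:perm}, the finite map above factors through a finite surjection $c:\Sigma\to\overline{p(Y)}$. Since the fibres of $b$ are irreducible, the components of a general fibre of $Y\to p(Y)$ correspond to the points of a fibre of $c$. Therefore
\[
\IH^*\bigl(\overline{p(Y)},L_Y\bigr)=\IH^*(\Sigma).
\]
This space is one-dimensional and lies in degree $0$, because $\Sigma$ is the quotient of a vector space by a finite linear group.

Hence $\IH^*(\cU^n_\mu)$ is even. Its dimension is the number of triples $(m,\pi,\nu)$ as in Proposition~\ref{prop:general}\eqref{it:dim} such that $m\in\N^{I\times J}$ and each $\pi_{ij}$ has at most $m_{ij}$ parts. The generating function for these triples is \eqref{eqn:nahm}.
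\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
Apply Proposition~\ref{prop:general} to the group $H$ and the surface $X_G$. The simple roots $\beta_j$ of $H$ are indexed by $J$, and the exceptional curves by $I$. A bundle in $\cC^n_H$ has a flag which is constant away from the exceptional curves. So $\cC^n_H$ lies in the union of the $M_\tau$ with $k(\tau)=0$, and has dimension at most $h_Hn$.

Since $\cC^n_H$ is closed, its components of that dimension are the closures of the sets $M_\tau$ described in Proposition~\ref{prop:general}\eqref{it:central}. They are indexed by dominant coweights $\lambda_i$ of $H$, together with partitions $\pi'_{ji}$ whose parts are at most $m_{ij}:=\la\beta_j,\lambda_i\ra$. The integers $m_{ij}\geq0$ are arbitrary because $H$ is adjoint. The charge is
\[
\frac12\sum_{i,i'}(C_G)_{ii'}(\lambda_i,\lambda_{i'})+\sum_{i,j}|\pi'_{ji}|
=Q(m)+\sum_{i,j}|\pi'_{ji}|,
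\]
because the fundamental coweights of $H$ have Gram matrix $C^{-1}$. At the generic point of the $i$-th curve, the bundle lies in the semi-infinite orbit of $\lambda_i$. So its class is given by the $\lambda_i$ modulo coroots, which is $[m]$. Taking $\pi_{ij}$ to be the transpose of $\pi'_{ji}$ yields exactly the pairs $(m,\pi)$ of Theorem~\ref{thm:mv}.
\end{proof}

\section{Hyperbolic restriction}
\label{sect:hyp}

This section proves Proposition~\ref{prop:hyp}. We use two facts about a variety with symplectic singularities. First, it is the union of finitely many symplectic leaves, the smooth locus being the open one \cite[Theorem~2.3]{ka}. Second, since its singularities are klt, the form $\Omega$ has a pull-back along any morphism from a smooth variety, and these pull-backs are compatible with composition \cite[Theorem~1.3]{ke}. The pull-back to a leaf is the symplectic form of that leaf; see the proof of \cite[Theorem~2.5]{ka}.

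By a \emph{stratum} we mean a connected component of the $\Gamma$-fixed locus in a leaf of $\cU(d)$. Each stratum is smooth and symplectic. By Lemma~\ref{lem:uhl}, $M$ is a stratum. Averaging over $\Gamma$ shows that the Hamiltonian vector fields of $\Gamma$-invariant functions span the tangent spaces of every stratum. Their local flows preserve all the strata, and hence preserve $U$. So $U$ is a union of strata, and $\IC(U)$ is locally constant along each of them.

\begin{lem}\label{lem:isotropic}
Let $Z\subset U$ be a stratum and let $Y\subset A\cap Z$ be an irreducible subvariety. Then $2\dim Y-\dim p(Y)\leq\dim Z$. The same holds for limits as $t\to\infty$.
\end{lem}
\begin{proof}
Shrink $Y$ so that $p(Y)$ is a smooth variety and $Y\to p(Y)$ is smooth. The action extends to a morphism $\C\times Y\to\cU(d)$. The pull-back of $\Omega$ along it is regular and invariant under scaling of the first factor. It is therefore pulled back from $\{0\}\times Y$. Restricting to $\{1\}\times Y$, we see that $\Omega|_Y$ is pulled back from $p(Y)$. So the tangent spaces to the fibres of $p|_Y$ are orthogonal to $TY$ inside $TZ$. This gives $\dim Y-\dim p(Y)\leq\dim Z-\dim Y$.
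\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hyp}]
Let $\Phi=p_!(\IC(U)|_A)$. By Braden's theorem \cite{br}, $\Phi$ is a direct sum of shifted simple perverse sheaves, and its Verdier dual is the analogous complex for the opposite action.

Let $W\subset U^{\C^\times}$ be irreducible of dimension $s$, and let $x\in W$ be general. For every stratum $Z$, Lemma~\ref{lem:isotropic} gives
\[
2\dim(p^{-1}(x)\cap Z)\leq\dim Z-s.
\]
The complex $\IC(U)|_Z$ lies in degrees $\leq-\dim Z$, and in degrees $<-\dim Z$ if $Z\neq M$. So $\Phi_x$ lies in degrees $\leq-s$. The same estimate applies to the dual of $\Phi$, and therefore $\Phi$ is a semisimple perverse sheaf.

The summand of $\Phi$ with support $\overline W$ is determined by $\cH^{-s}(\Phi)$ at the generic point of $W$. Put $P=p^{-1}(x)$. The strict estimates above give $H^{-s}_c(P\smallsetminus M,\IC(U))=0$, so there is an exact sequence
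\[
H_c^{-s-1}(P\smallsetminus M,\IC(U))\to H_c^{\dim M-s}(P\cap M)\to\cH^{-s}_x(\Phi)\to0.
\]
The middle term has a basis given by the components of $P\cap M$ of dimension $(\dim M-s)/2$, and it is pure of weight $\dim M-s$. The first term has smaller weights, because $\IC(U)$ is pure of weight $\dim M$. So the first map is zero. As $x$ varies, these components sweep out the relevant subvarieties $Y$ with $\overline{p(Y)}=\overline W$. We conclude that
\[
\Phi\cong\bigoplus_{Y\text{ relevant}}\IC\bigl(\overline{p(Y)},L_Y\bigr).
\]

Scaling of $\C^2$ contracts $U$ to its vertex, so $\IH^*(U)$ is pure. The equivariant spectral sequence therefore degenerates, and the equivariant cohomology of $\IC(U)$ is $H^*(U,\IC(U))\otimes H^*(B\C^\times)$. That of $\Phi$ is $H^*(\Phi)\otimes H^*(B\C^\times)$, since $\Phi$ is perverse and the action on its support is trivial. By the localization theorem, these two graded modules become isomorphic after inverting the generator of $H^2(B\C^\times)$. Since $\dim M$ and all the $\dim p(Y)$ are even, the proposition follows.
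\end{proof}

\section{Clusters of base points}
\label{sect:clusters}

This section proves Proposition~\ref{prop:general}, so $G$ is any simple group. We use the classical language of infinitely near points, for which see \cite{ca}. We also use the following fact.
\begin{equation}\label{eqn:P1}
\parbox{0.85\textwidth}{A $T$-bundle $\cT$ on $\PP^1$ comes from a $B$-bundle whose induced $G$-bundle is trivial if and only if $\delta_{\PP^1}(\cT)\in\Lpos$.}
\end{equation}
Indeed, such a $B$-bundle is a map $\PP^1\to G/B$. The effective curve classes in $G/B$ form the cone $\Lpos$, and each is represented by a map from $\PP^1$, obtained by smoothing a chain of Schubert curves.

\subsection{Types}

Let $F\in\cB^n_\mu$ have a flag. Blow up its base points, then the base points of the resulting rational section, and so on. This gives a canonical modification $\sigma:X'\to\Xb$ on which the flag is regular. So $\sigma^*F$ is induced from a framed $B$-bundle. The associated $T$-bundle $\cT$ has the form
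\begin{equation}\label{eqn:T}
\cT_\eta=\sigma^*\cT(m)_\eta\otimes\cO\Bigl(\sum_{p\in\cK}\la\eta,\theta_p\ra e_p\Bigr)
\end{equation}
for unique $m\in\Lambda^J$ and $\theta_p\in\Lambda$, and $[m]=\mu$. Since $\sum_\alpha\la\alpha,x\ra^2=2h^\vee(x,x)$, where the sum runs over all roots, the charge is
\begin{equation}\label{eqn:charge}
n=Q(m)+\frac12\sum_p(\theta_p,\theta_p).
\end{equation}

Let $E_j'$ be the strict transform of $E_j$. Write $p'\to p$, or $p'\to j$, if at the time it is blown up the point $p'$ lies on the strict transform of the exceptional curve of $p$, or of $E_j$. Then
\begin{equation}\label{eqn:prox}
\delta_{D_p}(\cT)=\theta_p-\sum_{p'\to p}\theta_{p'},\qquad
\delta_{E_j'}(\cT)=m_j-\sum_{p'\to j}\theta_{p'}.
\end{equation}
The bundle $\sigma^*F$ is trivial on each $D_p$, so $\delta_{D_p}(\cT)\in\Lpos$. Also, $\theta_p=\delta_{e_p}(\cT)$ is a nonzero element of $\Lpos$, because the flag is not constant along the fibre over a base point.

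A \emph{type} $\tau$ consists of an element $m$ with $[m]=\mu$, the combinatorial structure $(\cK,\to)$ of some cluster, and weights $\theta_p\in\Lpos\smallsetminus\{0\}$. We require that \eqref{eqn:charge} holds and that $\delta_{D_p}\in\Lpos$ for all $p$, where $\delta_{D_p}$ is given by \eqref{eqn:prox}. Types are taken up to relabelling of $\cK$. There are finitely many, since \eqref{eqn:charge} is positive definite. Let $M_\tau$ be the set of bundles with a flag of type $\tau$.

Let $K_\tau$ be the variety of labelled clusters with structure $(\cK,\to)$. Choose their points one at a time. The exceptional curves always have normal crossings, and two of them meet at most once. So a point is required to lie on $0$, $1$ or $2$ of these curves, and it varies in a smooth irreducible variety of dimension $2$, $1$ or $0$, respectively. The first case occurs exactly for the base points in $X\smallsetminus E$; let $k(\tau)$ be their number. Thus $K_\tau$ is smooth and irreducible, it maps smoothly to $(X\smallsetminus E)^{k(\tau)}$ with irreducible nonempty fibres, and
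\begin{equation}\label{eqn:dimK}
\dim K_\tau\leq|\cK|+k(\tau).
\end{equation}
Equality holds if and only if no point lies on two curves.

\subsection{The bundles of a given type}

Fix a cluster in $K_\tau$, and define $\cT$ by \eqref{eqn:T}. Let $\mathbb A$ be the set of isomorphism classes of framed $B$-bundles on $X'$ with $T$-bundle $\cT$. Filter $N$ by $T$-stable normal subgroups so that it is built from its root groups by central extensions. By Lemma~\ref{lem:coh}, the line bundles $\cT_\alpha(-\ell)$ have no $H^0$ and no $H^2$. So at each step lifts exist, they have no automorphisms, and they form a torsor under $H^1(\cT_\alpha(-\ell))$. It follows that $\mathbb A$ is an affine space. By cohomology and base change, these spaces form a tower of torsors under vector bundles over $K_\tau$, which carries a universal family.

If $\sigma^*F$ is induced from a point of $\mathbb A$, then $\sigma^*\ad F$ is filtered by copies of $\cO$ and by the $\cT_\alpha$ for all roots $\alpha$. As $\chi(\cO(-\ell))=0$, we get $2e(n,\mu)=\sum_\alpha h^1(\cT_\alpha(-\ell))$. By Lemma~\ref{lem:coh},
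\begin{equation}\label{eqn:dimA}
\begin{split}
\dim\mathbb A=\sum_{\alpha>0}h^1(\cT_\alpha(-\ell))
&=e(n,\mu)-\frac12\sum_p\sum_{\alpha>0}\la\alpha,\theta_p\ra\\
&=e(n,\mu)-\sum_p\hgt\theta_p.
\end{split}
\end{equation}
The next lemma shows in particular that such bundles $F$ exist.

\begin{lem}\label{lem:generic}
Let $D$ be one of the curves $D_p$ or $E_j'$. The points of $\mathbb A$ whose induced $G$-bundle is trivial on $D$ form an open subset. It is nonempty if and only if $\delta_D(\cT)\in\Lpos$.
\end{lem}
\begin{proof}
Openness is clear. By Lemma~\ref{lem:coh}, $H^2(\cT_\alpha(-D-\ell))=0$. So each restriction map $H^1(X',\cT_\alpha(-\ell))\to H^1(D,\cT_\alpha)$ is surjective. By induction along the filtration of $N$, every $B$-bundle on $D$ with $T$-bundle $\cT|_D$ is the restriction of a point of $\mathbb A$. Now apply \eqref{eqn:P1}.
\end{proof}

Let $\tM_\tau$ be the open subset of the tower where the induced $G$-bundle is trivial on every $D_p$. By Lemma~\ref{lem:generic}, it is dense in each fibre $\mathbb A$. By Lemma~\ref{lem:descent}, the universal $G$-bundle descends, giving a morphism $\tM_\tau\to\cB^n_\mu$. Each descended bundle has a flag. Every $p\in\cK$ is a base point of that flag, since regularity at $p$ would force $\theta_p=0$. So the image of the morphism is $M_\tau$. Since flags are unique, its fibres are the orbits of the finite group of automorphisms of $\tau$.

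\begin{proof}[Proof of Proposition~\ref{prop:general}, except for part \eqref{it:central}]
The assertions before \eqref{it:dim} have just been established. From \eqref{eqn:dimK} and \eqref{eqn:dimA} we obtain
\[
\dim M_\tau\leq e(n,\mu)+k(\tau)-\sum_p(\hgt\theta_p-1)\leq e(n,\mu)+k(\tau).
\]
So $\tau$ is extremal if and only if no point lies on two curves and every $\theta_p$ is a simple coroot.

Suppose that this is the case. The condition $\delta_{D_p}\in\Lpos$ says that there is at most one $p'$ with $p'\to p$, and that $\theta_{p'}=\theta_p$ if there is one. Hence $\cK$ is a disjoint union of chains $p_a\to\cdots\to p_2\to p_1$, each having a constant weight $\alpha_i^\vee$. The first point $p_1$ lies either in $X\smallsetminus E$ or on exactly one $E_j$, and the later points of the chain lie on no strict transform of an $E_j$. Conversely, every such collection of chains satisfies these conditions.

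Let $\pi_{ij}$ record the lengths of the chains of weight $\alpha_i^\vee$ starting on $E_j$. Let $\nu_i$ record the lengths of those starting in $X\smallsetminus E$. Then \eqref{eqn:charge} gives \eqref{it:dim}. The automorphisms of $\tau$ permute the chains belonging to equal parts of the same partition, which gives \eqref{it:perm}. Finally, if $\pi_{ij}$ has $l_{ij}$ parts, then \eqref{eqn:prox} reads
\[
\delta_{E_j'}(\cT)=\sum_i(m_{ij}-l_{ij})\alpha_i^\vee.
\]
So \eqref{it:triv} follows from Lemma~\ref{lem:generic}.
\end{proof}

\subsection{Bundles trivial away from the exceptional curves}

Assume now that $\mu$ is trivial and that $\tau$ is extremal with $k(\tau)=0$. Then $X^\circ$ is the complement in $X'$ of all the exceptional curves. With $\lambda_j$ as in Proposition~\ref{prop:general}\eqref{it:central}, we have $\cT_{\alpha_i}=\cO(\Delta_i)$, where
\[
\Delta_i=-\sum_j\la\alpha_i,\lambda_j\ra\,\sigma^*E_j+\sum_p\la\alpha_i,\theta_p\ra e_p.
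\]
For a divisor $\Delta$ supported on the exceptional curves, consider the restriction map
\[
r_\Delta:H^1(X',\cO(\Delta-\ell))\to H^1(X^\circ,\cO(-\ell)).
\]

\begin{lem}\label{lem:restrict}
We have $r_\Delta=0$ if and only if $\Delta\leq R$.
\end{lem}
\begin{proof}
If $\Delta\leq R$, then $r_\Delta$ factors through $H^1(\cO(R-\ell))$. This space is dual to $H^1(X',\cO(-2\ell))=H^1(\PP^2,\cO(-2))^\Gamma=0$.

For the converse, cover $X'$ by $X'\smallsetminus\ell$ and $X^\circ$. For any divisor $Z$ supported on the exceptional curves, the function $1$ on the overlap defines a class $u_Z\in H^1(\cO(Z-2\ell))$. These classes are compatible with increasing $Z$. Since $H^0(X^\circ,\cO(-2\ell))=0$, we have $u_Z=0$ if and only if $1$ is a section of $\cO(Z)$ on $X'\smallsetminus\ell$, that is, if and only if $Z\geq0$.

The target of $r_\Delta$ is the direct limit of the spaces $H^1(\cO(\Delta'-\ell))$ over divisors $\Delta'\geq\Delta$ supported on the exceptional curves. So if $r_\Delta=0$, one of the maps $H^1(\cO(\Delta-\ell))\to H^1(\cO(\Delta'-\ell))$ is zero. Its Serre dual sends $u_{R-\Delta'}$ to $u_{R-\Delta}$. Hence $R-\Delta\geq0$.
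\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:general}\eqref{it:central}]
The coefficient of $E_j'$ in $R-\Delta_i$ is $\la\alpha_i,\lambda_j\ra$. If $p$ is the $a$-th point of a chain of weight $\alpha_{i'}^\vee$ starting on $E_j$, then the coefficient of $D_p$ is
\[
\la\alpha_i,\lambda_j\ra+a\bigl(1-\la\alpha_i,\alpha_{i'}^\vee\ra\bigr).
\]
This equals $\la\alpha_i,\lambda_j\ra-a$ if $i'=i$, and exceeds $\la\alpha_i,\lambda_j\ra$ otherwise. By Lemma~\ref{lem:restrict}, the conditions in \eqref{it:central} therefore say that $r_{\Delta_i}=0$ for all $i$, on every cluster of type $\tau$.

Passing to the quotient of $B$ given by $T$ and the root group of $\alpha_i$ defines a surjection $\xi_i:\mathbb A\to H^1(\cO(\Delta_i-\ell))$. If $F\in\cC^n$, its flag is constant on $X^\circ$, so the framed $B$-bundle is trivial there and $r_{\Delta_i}(\xi_i)=0$. Thus if $M_\tau\subset\cC^n$, the map $r_{\Delta_i}$ vanishes on a dense subset, and is zero.

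Conversely, suppose that all the $r_{\Delta_i}$ vanish. Let $P_i\supset B$ be the minimal parabolic subgroup attached to $\alpha_i$. For $F\in M_\tau$, the $P_i/B$-bundle associated to its $B$-bundle depends only on $\cT$ and $\xi_i$. It is therefore trivial on $X^\circ$, compatibly with the framing. Its constant sections show that, after the framing is changed by any element of $P_i$, the bundle $F$ still has a flag that is regular on $X^\circ$.

So the irreducible set $P_i\cdot M_\tau$ lies in the union of the $M_{\tau'}$ with $k(\tau')=0$. That union has dimension at most $\dim M_\tau$, by \eqref{it:dim}. Hence $\overline{M_\tau}$ is stable under every $P_i$, and so under $G$.

Let $\dot w_0$ represent the longest element of the Weyl group. For general $F\in M_\tau$, we now have $\dot w_0\cdot F\in M_\tau$. So $F|_{X^\circ}$ has two Borel reductions that are opposite along $\ell$. The locus where they fail to be opposite is a divisor in $\PP^2\smallsetminus0$ that misses $\ell_\infty$, and is therefore empty. Thus $F|_{X^\circ}$ is induced from a framed $T$-bundle, which is trivial. So $F\in\cC^n$. Since $\cC^n$ is closed, $M_\tau\subset\cC^n$.
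\end{proof}

\section{Consequences}
\label{sect:conseq}

\subsection{Existence of bundles}

A nonempty variety has nonzero intersection cohomology, so Theorem~\ref{thm:nahm} tells us which instanton numbers occur.

\begin{cor}
Let $n_\mu$ be the least value of $Q(m)$ for $m\in\N^{I\times J}$ with $[m]=\mu$. Then $\Bun^n_\mu$ is nonempty if and only if $n\in n_\mu+\N$.
\end{cor}
\begin{proof}
The coroot lattice is even, so the class of $Q(m)$ modulo $\Z$ depends only on $[m]$. Some $d_i$ equals $1$. Hence the coefficient of $q^n$ in \eqref{eqn:nahm} is positive exactly for $n\in n_\mu+\N$.
\end{proof}

For example, let $G=E_8$ and let $\Gamma$ be binary icosahedral, so that $\mu$ is trivial. Then $2Q$ is the norm on the lattice $E_8\otimes E_8$. Its minimal vectors are the tensor products of two roots \cite[Chapter~7]{ki}. Those with $m\geq0$ are the $120$ products of a positive root with the highest root. So the series \eqref{eqn:nahm} begins
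\[
\frac{1+120q^2+\cdots}{(q)_\infty^8}=1+8q+164q^2+\cdots.
\]

\subsection{Cyclic groups}

Let $G$ be simply-laced and let $\Gamma$ be cyclic of order $k$. Up to a power of $q$, the right-hand side of \eqref{eqn:nahm} is then a string function of the level $k$ vacuum module of the affine Lie algebra of $G$. This is the formula conjectured by Kuniba, Nakanishi and Suzuki \cite{kns} and proved by vertex operator methods; see \cite{ge,bkp}, and \cite{ot} for twisted algebras. So Theorem~\ref{thm:nahm} gives the dimensions predicted in \cite{bf} for that module. For non-cyclic $\Gamma$, the Nahm sum takes the place of the string function.

\subsection{Relation to small representations}

Keep $G$ simply-laced and $\Gamma$ cyclic of order $k$. An element $m\in\Lambda^J$ can be written uniquely as $m_j=\beta_j-\beta_{j+1}$, where $\beta_1,\dots,\beta_k\in\frac1k\Lambda$ have sum $0$. Then $Q(m)=\frac12\sum_j(\beta_j,\beta_j)$, and $[m]$ is determined by the class of $\beta_1$ in $\frac1k\Lambda/\Lambda$.

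Let this class be that of a minuscule coweight $\omega$ with $k\omega\in\Lambda$. The shortest vectors in $\omega+\Lambda$ form the Weyl group orbit of $\omega$. So for $n=k(\omega,\omega)/2$, the MV cycles correspond to the chains $\beta_1\geq\cdots\geq\beta_k$ in that orbit with sum $0$. These chains index Seshadri's standard monomials \cite{se} in the zero weight space of the representation of the dual group with highest weight $k\omega$. For $3\omega_1$ in type $E_6$ and $2\omega_7$ in type $E_7$, there are $24$ and $21$ of them. These are the dimensions of the Springer representations $\phi_{24,12}$ and $\phi_{21,36}$, which \cite{ah} attaches to those two small representations.

\subsection{Remaining questions}
\label{subsect:open}

Hyperbolic restriction forgets the cohomological grading, so Theorem~\ref{thm:nahm} gives total dimensions only. We have also required $\mu$ to take values in a torus, since otherwise there is no action of $T$. Proposition~\ref{prop:hyp} allows $\Gamma$ to act nontrivially at the origin, but we have no closed formula for the number of relevant subvarieties in that generality. Finally, Theorem~\ref{thm:dual} is a bijection between sets of cycles. For trivial $\mu$, the results of \cite{ah} suggest that the spans of these two sets are isomorphic, up to a sign twist, as representations of the Weyl group of $G$. We have not proved this.

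\begin{thebibliography}{BFN}

\bibitem[AH]{ah} P.~N. Achar and A.~Henderson, \emph{Geometric Satake, Springer correspondence, and small representations}, Selecta Math. \textbf{19} (2013), 949--986.

\bibitem[Be]{be} A.~Beauville, \emph{Symplectic singularities}, Invent. Math. \textbf{139} (2000), 541--549.

\bibitem[Br]{br} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups \textbf{8} (2003), 209--216.

\bibitem[BF]{bf} A.~Braverman and M.~Finkelberg, \emph{Pursuing the double affine Grassmannian I: transversal slices via instantons on $A_k$-singularities}, Duke Math. J. \textbf{152} (2010), 175--206.

\bibitem[BFG]{bfg} A.~Braverman, M.~Finkelberg and D.~Gaitsgory, \emph{Uhlenbeck spaces via affine Lie algebras}, in: The unity of mathematics, Progr. Math. 244, Birkh\"auser, 2006; arXiv:math/0301176.

\bibitem[BFN]{bfn} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Instanton moduli spaces and $\mathcal W$-algebras}, Ast\'erisque \textbf{385} (2016).

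\bibitem[BKP]{bkp} M.~Butorac, S.~Ko\v zi\'c and M.~Primc, \emph{Parafermionic bases of standard modules for affine Lie algebras}, arXiv:2002.00435.

\bibitem[CA]{ca} E.~Casas-Alvero, \emph{Singularities of plane curves}, Cambridge University Press, 2000.

\bibitem[Fr]{fr} I.~B. Frenkel, \emph{Representations of affine Lie algebras, Hecke modular forms and Korteweg--de Vries type equations}, in: Lecture Notes in Math. 933, Springer, 1982.

\bibitem[Ge]{ge} G.~Georgiev, \emph{Combinatorial constructions of modules for infinite-dimensional Lie algebras, II. Parafermionic space}, arXiv:q-alg/9504024.

\bibitem[He]{he} A.~Henderson, \emph{Involutions on the affine Grassmannian and moduli spaces of principal bundles}, arXiv:1512.04254.

\bibitem[Ka]{ka} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. \textbf{600} (2006), 135--156.

\bibitem[Ke]{ke} S.~Kebekus, \emph{Pull-back morphisms for reflexive differential forms}, Adv. Math. \textbf{245} (2013), 78--112.

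\bibitem[Ki]{ki} Y.~Kitaoka, \emph{Arithmetic of quadratic forms}, Cambridge University Press, 1993.

\bibitem[Kr]{kr} P.~B. Kronheimer, \emph{Instantons and the geometry of the nilpotent variety}, J. Differential Geom. \textbf{32} (1990), 473--490.

\bibitem[KNS]{kns} A.~Kuniba, T.~Nakanishi and J.~Suzuki, \emph{Characters in conformal field theories from thermodynamic Bethe ansatz}, Modern Phys. Lett. A \textbf{8} (1993), 1649--1659.

\bibitem[MV]{mv} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. \textbf{166} (2007), 95--143.

\bibitem[Nah]{nahm} W.~Nahm, \emph{Conformal field theory and torsion elements of the Bloch group}, in: Frontiers in number theory, physics, and geometry II, Springer, 2007.

\bibitem[Na1]{na} H.~Nakajima, \emph{Quiver varieties and branching}, SIGMA \textbf{5} (2009), 003.

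\bibitem[Na2]{na2} H.~Nakajima, \emph{Lectures on perverse sheaves on instanton moduli spaces}, in: IAS/Park City Math. Ser. 24, Amer. Math. Soc., 2017.

\bibitem[OT]{ot} M.~Okado and R.~Takenaka, \emph{Parafermionic bases of standard modules for twisted affine Lie algebras of type $A_{2l-1}^{(2)}$, $D_{l+1}^{(2)}$, $E_6^{(2)}$ and $D_4^{(3)}$}, arXiv:2109.08892.

\bibitem[PZ]{pz} M.~Porrati and A.~Zaffaroni, \emph{M-theory origin of mirror symmetry in three dimensional gauge theories}, arXiv:hep-th/9611201.

\bibitem[Re]{re} M.~Reeder, \emph{Zero weight spaces and the Springer correspondence}, Indag. Math. \textbf{9} (1998), 431--441.

\bibitem[Se]{se} C.~S. Seshadri, \emph{Geometry of $G/P$, I: Theory of standard monomials for minuscule representations}, in: C.~P. Ramanujam, a tribute, Springer, 1978.

\bibitem[WW]{ww} L.~Wang and S.~Wang, \emph{Modular Nahm sums for the inverse Cartan matrix of type $D_r$}, arXiv:2607.08606.

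\bibitem[Za]{za} D.~Zagier, \emph{The dilogarithm function}, in: Frontiers in number theory, physics, and geometry II, Springer, 2007.

\end{thebibliography}

\end{document}
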